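# Complex structures on the six-sphere without meromorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many complex structures on $S^6$ of algebraic dimension zero and Kodaira dimension zero. They come from an automorphism of positive entropy of a K3 surface. We also prove that the torus fibrations on the earlier examples persist, with their multiplicities, under arbitrary deformations. Consequently the new structures are not deformation equivalent to those examples, and $S^6$ has infinitely many deformation classes of complex structures.

## 1. Introduction

A *complex six-sphere* is a complex manifold diffeomorphic to $S^6$.

**Previous results.** The first complex six-spheres were found by Alpöge and Claude [AC], and Engel [En] gave a geometric proof. They are fibred in complex 2-tori over $\mathbb P^1$, with multiple fibres of multiplicities 3 and 4. Liu and Rollenske [LR] constructed a family with a single multiple fibre, of multiplicity 4, and proved that its members are not biholomorphic to those of [AC]. They also report further families found by Engel, and ask whether all constructions of this kind lie in one connected family.

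Viaclovsky constructed a two-parameter family [V1], examples with arbitrarily large Kuranishi spaces [V2], and examples $X_{3k,4l}$ with any coprime multiplicities $3k,4l$ [V3]. He asks whether the $X_{3k,4l}$ lie in distinct deformation classes [V3, §1.1].

To my knowledge, every complex six-sphere constructed so far is fibred in tori over $\mathbb P^1$ and has algebraic dimension one.

**New results.**

**Theorem A.** *There are complex six-spheres $Y_k$, indexed by all sufficiently large integers $k$, with the following properties.*

1. *$Y_k$ contains exactly one irreducible compact complex surface $H$, a primary Hopf surface. In particular, every meromorphic function on $Y_k$ is constant.*
2. *$K_{Y_k}^{12}\cong\mathcal O(n_kH)$, where $n_k=24k+n_0>0$ and $n_0$ is independent of $k$. In particular, the $Y_k$ have Kodaira dimension zero and are pairwise non-biholomorphic.*

Call a complex six-sphere $X$ *torus-fibred* if there is a holomorphic map $f:X\to\mathbb P^1$ with connected fibres, whose general fibre is a complex torus, such that
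$$K_X^m\cong f^*\mathcal O(n)\quad\text{for some } m>0,\ n\in\mathbb Z.\tag{1}$$
Condition (1) is automatic when all fibres are irreducible, because $K_X$ is represented by a divisor supported in fibres. So the examples of [AC, En, LR, V1, V2, V3] are torus-fibred. The *multiplicity* of a fibre is the greatest common divisor of the multiplicities of its components.

Two compact complex manifolds are *deformation equivalent* if they are joined by a finite chain of smooth proper families over connected complex spaces. One may take these spaces to be discs.

**Theorem B.** *Every complex manifold deformation equivalent to a torus-fibred complex six-sphere is torus-fibred, with the same ratio $n/m$ and the same multiplicities of multiple fibres.*

**Corollary C.**

1. *No $Y_k$ is deformation equivalent to a torus-fibred complex six-sphere.*
2. *The Liu–Rollenske spheres are not deformation equivalent to the Alpöge–Claude spheres.*
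3. *The spheres $X_{3k,4l}$ lie in pairwise distinct deformation classes. Hence $S^6$ has infinitely many deformation classes of complex structures.*

The corollary is immediate from the two theorems and answers both questions above. I do not know whether different $Y_k$ are deformation equivalent.

**Sources of ideas.** Dividing a $\mathbb C^*$-bundle by a contracting lift of a surface automorphism is the starting point of [En]. We use a K3 automorphism of McMullen [Mc] and a gluing in the style of Kato [Ka]. We then replace an elliptic curve by a Hopf surface; compare Tsuji's surgery [Ts]. The topological argument is modelled on Cappell–Shaneson [CS]. Section 6 adapts an argument of Campana, Demailly and Peternell [CDP], and we prove everything we need from it.

Theorem A is proved in §§2–5, independently of the earlier constructions. Theorem B is proved in §§6–8.

## 2. A K3 automorphism

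**Proposition 2.1.** *There exist a projective K3 surface $S$ with holomorphic 2-form $\omega\ne0$, an automorphism $g$, a fixed point $p$ of $g$, a smooth rational curve $C\subset S\setminus\{p\}$, and a line bundle $M$, such that:*

- (a) *$g^*-1$ is bijective on $H^2(S,\mathbb Z)$;*
- (b) *$g^*\omega=\zeta\omega$ with $\zeta^{12}=1$;*
- (c) *$g^*M\otimes M^{-1}\cong\mathcal O_S(C)$.*

*Proof.* By [Mc, Theorem 8.1], some projective K3 surface $S$ has an automorphism $g$ whose spectral radius on $H^2$ is the Salem number $\lambda_{18}=1.188368\ldots$. Its minimal polynomial is
$$P=x^{18}-x^{17}+x^{16}-x^{15}-x^{12}+x^{11}-x^{10}+x^9-x^8+x^7-x^6-x^3+x^2-x+1.$$
The characteristic polynomial of $g^*$ is $PQ$, where $Q$ is a product of cyclotomic polynomials and has degree 4. Since $S$ is projective, $g^*$ has finite order on the transcendental lattice. So $L=\ker P(g^*)$ lies in $\operatorname{Pic}S$, and it has signature $(1,17)$.

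We check that $Q=\Phi_{12}$. Let $x$ be a primitive $j$-th root of unity. Then $x^{-9}P(x)$ equals $-1$ for $j=1,2,3,4,6$, and equals the unit $(x+x^{-1})^2$ for $j=5,10$.

If $Q$ involved only these $j$, then $P$ and $Q$ would have resultant $\pm1$. So $L$ would be an orthogonal summand of $H^2(S,\mathbb Z)$, hence even unimodular. The reflection group of the even unimodular lattice of signature $(1,17)$ has finite index in its isometry group [Vi], so its chambers have finite stabilisers. But $g^*|_L$ has infinite order and preserves the chamber containing the projection of an ample class. This is a contradiction.

Thus $Q=\Phi_8$ or $\Phi_{12}$. For an isometry of an even unimodular lattice, the characteristic polynomial takes at $1$ a value whose absolute value is a square [GM, §6]. Since $P(1)\Phi_8(1)=-2$, we get $Q=\Phi_{12}$.

Now $P(1)\Phi_{12}(1)=-1$ gives (a). The transcendental lattice is $\ker\Phi_{12}(g^*)$, which gives (b) and $\operatorname{Pic}S=L$. The Lefschetz number of $g$ is 3, so $g$ has a fixed point $p$.

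The discriminant group of $L$ has at most 4 generators. An even lattice of signature $(1,r-1)$ whose discriminant group has at most $r-9$ generators contains $E_8(-1)$ [Ni, Corollary 1.13.5]. Choose $h\in L$ orthogonal to such a sublattice, with $h^2>0$. After a change of sign and an element of the Weyl group, $h$ is nef.

The smooth rational curves orthogonal to $h$ form an ADE configuration and span all roots in $h^\perp$. There are therefore at least eight of them, and two are disjoint. Let $C$ be one of these two that misses $p$. Finally, $g^*-1$ has determinant $P(1)=-1$ on $\operatorname{Pic}S$, which gives (c). ∎

## 3. An auxiliary threefold

Choose a Hermitian metric on $M$, and give $g^*M$ and $M^{-1}$ the induced metrics. Let $\sigma$ be a section of $g^*M\otimes M^{-1}$ with divisor $C$, scaled so that $|\sigma|<1/4$. Put
$$W=\{(s,x,y): s\in S,\ x\in M_{g(s)},\ y\in M_s^{-1},\ xy=\sigma(s),\ |x|<2,\ |y|<2\}.$$
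This threefold is smooth because $d\sigma\neq0$ along $C$.

The open subsets $W_x=\{|x|>1/2\}$ and $W_y=\{|y|>1/2\}$ are disjoint. They are the full annulus bundles $\{1/2<|x|<2\}$ and $\{1/2<|y|<2\}$ over $S$. Identify them by the biholomorphism
$$\tau:W_x\to W_y,\qquad (s,x)\mapsto(g(s),\,y=x^{-1}),$$
and call the quotient $V$.

The map $\tau$ takes $\{|x|=1\}$ to $\{|y|=1\}$, and takes the side $|x|>1$ to the side $|y|<1$. So $V$ is obtained from the compact manifold $W_1=\{|x|\le1,|y|\le1\}$ by gluing its two boundary components, and it is a compact complex threefold.

The circle acts on $V$ by $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$. Its fixed set is the curve $\{x=y=0\}$, which we also call $C$. The action is free elsewhere.

**Lemma 3.1.**

- (a) *$V/S^1$ is homeomorphic to the mapping torus of $g$.*
- (b) *$K_V^{12}$ is trivial.*
- (c) *$V$ contains no $S^1$-invariant compact complex surface.*

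*Proof.* (a) The map $(s,x,y)\mapsto(s,|x|^2-|y|^2)$ identifies $W_1/S^1$ with
$$\{(s,r):|r|\le1-|\sigma(s)|^2\}\cong S\times[0,1].$$
The two ends are glued by $g$.

(b) The expressions $\omega\wedge dx/x$ and $-\omega\wedge dy/y$ do not depend on local trivialisations, and they agree where $xy\ne0$. They define a nowhere vanishing 3-form on $W\setminus C$. It extends without zeros to $W$, since $C$ has codimension two. The map $\tau$ multiplies it by $\zeta$, so its twelfth power descends to $V$.

(c) Let $D\subset W$ be the preimage of such a surface. If $D$ meets a fibre of $W_x\to S$ or $W_y\to S$, or a fibre of $W\to S$ over $S\setminus C$, then it contains that whole annulus. Hence $D\cap W_x$ and $D\cap W_y$ are the preimages of compact curves $\Gamma_x,\Gamma_y\subset S$, possibly empty, with
$$\Gamma_y=g(\Gamma_x),\qquad \Gamma_x\setminus C=\Gamma_y\setminus C.$$
The first equation shows that they have the same number of components. The second then gives $\Gamma_x=\Gamma_y$. By Proposition 2.1(a), the class of this invariant curve is zero, so the curve is empty.

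Thus $D$ lies over $C$. The preimage of $C$ in $W$ consists of two irreducible surfaces, each of which meets $W_x\cup W_y$. So $D$ is empty. ∎

Near the fibre over $p$, use $w=y^{-1}$ as fibre coordinate. Then $\tau(s,w)=(g(s),\sigma(s)w)$. Regard $\sigma(p)\in\operatorname{End}M_p$ as a number $e^{2\pi ic}$ with $\operatorname{Im}c>0$. The annulus over $p$ closes up to an elliptic curve $E\subset V$. Its image in the mapping torus is the circle through $p$.

Write $w=e^{2\pi i\ell}$ and $A=dg_p$, so that $\det A=\zeta$. The normal bundle of $E$ is
$$N=(\mathbb C^2\times\mathbb C)\big/\big\langle (z,\ell)\mapsto(z,\ell+1),\ \ (z,\ell)\mapsto(Az,\ell+c)\big\rangle.\tag{2}$$
The circle acts on $N$ by real translations of $\ell$.

## 4. Replacing the elliptic curve by a Hopf surface

### The linear model

Fix a matrix $R_0$ with $e^{-2\pi iR_0}=A$. Put $R=R_0+kI$, where $k$ is a large integer, and set
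$$Z=e^{2\pi i\ell R/c}z,\qquad t=e^{-2\pi i\ell/c}.\tag{3}$$
These functions identify the quotient of $\mathbb C^2\times\mathbb C$ by the second generator in (2) with $\mathbb C^2\times\mathbb C^*$. Translation of $\ell$ by $\theta\in\mathbb R$ becomes
$$\Phi_\theta(Z,t)=(e^{2\pi i\theta R/c}Z,\ e^{-2\pi i\theta/c}t).$$
Thus $N=(\mathbb C^2\times\mathbb C^*)/\langle\Phi\rangle$, where
$$\Phi(Z,t)=\Phi_1(Z,t)=(G^{-1}Z,qt),\qquad q=e^{-2\pi i/c},\quad G=q^kG_0,\quad G_0=e^{-2\pi iR_0/c}.$$

We have $|q|<1$. For large $k$, the norm of $Z$ increases strictly and exponentially along the flow $\Phi_\theta$. So every flow line with $Z\ne0$ crosses $\{|Z|=1\}$ exactly once. Define
$$N^+=\big((\mathbb C^2\setminus0)\times\mathbb C\big)/\langle\Phi\rangle.$$
This is a line bundle over the primary Hopf surface $H=(\mathbb C^2\setminus0)/\langle G\rangle$, which we identify with $\{t=0\}$. We have $N^+\setminus H=N\setminus E$. The circle acts freely on $N^+$, with quotient $S^3\times\mathbb C$.

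Let $\rho$ be the flow-invariant function that equals $|t|$ on $\{|Z|=1\}$. It is continuous and proper on $N^+$, with zero set $H$. Extended by zero on $E$, it is also continuous and proper on $N$. So the sets $N_\varepsilon$ and $N^+_\varepsilon$ defined by $\rho<\varepsilon$ form neighbourhood bases of $E$ and $H$, and
$$N_\varepsilon\setminus E=N_\varepsilon^+\setminus H.$$

### The surgery

The germ of $g$ at $p$ need not be linearisable, so we glue with a smooth tubular neighbourhood.

Choose an $S^1$-invariant Hermitian metric on $V$, and identify $N$ with the orthogonal complement of $TE$. For small $\varepsilon$, the exponential map is an equivariant smooth open embedding $\Psi:N_{2\varepsilon}\to V$. Set
$$Y_k=(V\setminus E)\cup_\Psi N_\varepsilon^+.$$
This is a closed smooth 6-manifold with a circle action that fixes $C$ and is free elsewhere.

**Proposition 4.1.** *For large $k$, the complex structure of $V\setminus E$ extends to a complex structure on $Y_k$. The Hopf surface $H$ is a complex submanifold, and the circle action extends to a holomorphic $\mathbb C^*$-action.*

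*Proof.* Let $J_V$ and $J_N$ be the two complex structures, and put $\Theta=\Psi^*J_V-J_N$. In the coordinates $(Z,t)$, write this real endomorphism in blocks $\Theta_{ZZ},\Theta_{Zt},\Theta_{tZ},\Theta_{tt}$, where the first index denotes the target. We claim that, locally along $E$,
$$\Theta=O(|Z|),\qquad \Theta_{Zt}=O(|Z|^2).\tag{4}$$

Take $z$ to be coordinates on $S$ centred at $p$. Then (3) also gives local holomorphic coordinates on $V$, in which
$$\Psi(Z,t)=\big(Z+O(|Z|^2),\ t+\alpha(t)Z+O(|Z|^2)\big).$$
Here $\alpha(t)$ is a complex linear form depending smoothly on $t$. So $d\Psi$ is complex linear along $Z=0$, which gives the first estimate. The $Zt$-block of $d\Psi$ is $O(|Z|^2)$, and this property is preserved by products and inverses. That gives the second estimate.

Now let $Z$ range over a compact subset of $\mathbb C^2\setminus0$, and let $|q|^{n+1}\le|t|\le|q|^n$ with $n$ large. Since $\Phi$ is linear and preserves $\Theta$,
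$$\Theta(Z,t)=\Phi^n\circ\Theta(G^nZ,q^{-n}t)\circ\Phi^{-n}.\tag{5}$$
Put $b=\max(\|G_0\|,\|G_0^{-1}\|)$, which is independent of $k$, and put $a=b|q|^k<1$. Then
$$\|G^n\|\le a^n,\qquad \|G^{-n}\|\le b^{2n}a^{-n}.$$

Suppose a smooth function $h$ is $O(|Z|^j)$ along $Z=0$. By Taylor's theorem and the chain rule, all derivatives of order at most 8 of $h(G^nZ,q^{-n}t)$ are $O(a^{jn}|q|^{-8n})$ in our region. For the four blocks, (4) and (5) give:

| block | order $j$ | bound for the conjugating factors in (5) |
|---|---|---|
| $ZZ$ | 1 | $b^{2n}$ |
| $Zt$ | 2 | $b^{2n}a^{-n}\lvert q\rvert^{-n}$ |
| $tZ$, $tt$ | 1 | $1$ |

Hence all derivatives of $\Theta$ of order at most 8 are
$$O\big((b^3|q|^{k-9})^n\big).$$
Take $k$ so large that $b^3|q|^{k-9}<1$. Then these derivatives tend to zero as $t\to0$, so $\Theta$ extends by zero to a $C^8$ tensor across $H$.

We obtain a $C^8$ almost complex structure on $Y_k$ that agrees along $H$ with that of $N^+$. Its Nijenhuis tensor is continuous and vanishes off $H$, so it vanishes everywhere. The Newlander–Nirenberg theorem [NN] provides a holomorphic atlas, $C^1$-compatible with the given smooth structure.

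The submanifold $H$ has complex tangent spaces, so it is a complex submanifold with its original structure. The circle acts by biholomorphisms, by continuity. Since $\operatorname{Aut}Y_k$ is a complex Lie group, the action complexifies. ∎

## 5. Proof of Theorem A

Write $Y=Y_k$.

### $Y$ is diffeomorphic to $S^6$

Let $\bar Y=Y/S^1$. The circle acts on the normal bundle of $C$ with weights $1,-1$, and $\mathbb C^2/S^1\cong\mathbb R^3$. So $\bar Y$ is a closed topological 5-manifold, in which $C\cong S^2$ has an $\mathbb R^3$-bundle neighbourhood. By Lemma 3.1(a),
$$\bar Y=T^\circ\cup(S^3\times\Delta),\qquad T^\circ\cap(S^3\times\Delta)=S^3\times\Delta^*.$$
Here $T^\circ$ is the mapping torus of $g$ on $S\setminus\{p\}$, and $\Delta$ is a disc with coordinate $t$.

The space $S\setminus\{p\}$ is simply connected, and its reduced homology is $H_2(S)$, in degree two. By Proposition 2.1(a) and the Wang sequence, $T^\circ$ has the integral homology of a circle. Also $\pi_1(T^\circ)=\mathbb Z$.

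One turn of $t$ changes $\ell$ by $-c$, so it goes once around the mapping torus. Hence $\pi_1(S^3\times\Delta^*)\to\pi_1(T^\circ)$ is an isomorphism. Van Kampen and Mayer–Vietoris give $\pi_1(\bar Y)=1$ and $H_2(\bar Y)=0$. By Poincaré duality, $\bar Y$ is an integral homology 5-sphere.

Therefore $\bar Y\setminus C$ is simply connected. By Alexander duality it has the homology of $S^2$, generated by a sphere linking $C$. Over that sphere, the circle bundle $Y\setminus C\to\bar Y\setminus C$ is the Hopf bundle. The homotopy and Gysin sequences show that $Y\setminus C$ is simply connected and has the homology of $S^3$, generated by a 3-sphere linking $C$.

Since $C$ has real codimension four and this 3-sphere bounds in $Y$, we get
$$\pi_1(Y)=1,\qquad H_2(Y)=H_3(Y)=0.$$
By duality, $Y$ is a homotopy 6-sphere. Every smooth homotopy 6-sphere is diffeomorphic to $S^6$ [Sm, KM].

### $H$ is the only surface

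First, $H$ is the only $S^1$-invariant irreducible surface in $Y$. Any other would give an invariant closed surface in $Y\setminus H=V\setminus E$. Its closure in $V$ would be analytic by Remmert–Stein, contradicting Lemma 3.1(c).

Now let $D\subset Y$ be any irreducible surface, with resolution $\tilde D$. For a real $(2,2)$-form $\eta$ with $\partial\bar\partial\eta=0$, consider
$$h_\eta(\lambda)=\int_{\lambda D}\eta,\qquad\lambda\in\mathbb C^*.$$
This is the fibre integral of a $\partial\bar\partial$-closed form along $\tilde D\times\mathbb C^*\to\mathbb C^*$, so it is harmonic. If $\eta$ is strictly positive, then $h_\eta$ is positive, hence constant. A strictly positive $\eta$ exists by Gauduchon's theorem [LT]. Every $\eta$ is then a difference of strictly positive ones, so every $h_\eta$ is constant.

By the duality between Bott–Chern and Aeppli cohomology, the current $[\lambda D]-[D]$ is $i\partial\bar\partial$-exact. So $\mathcal O(\lambda D-D)$ has a flat Hermitian metric. It is trivial because $Y$ is simply connected.

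Take $\lambda\in S^1$ of infinite order. It acts projectively on the linear system $|D|$, so it fixes some member. That member is $S^1$-invariant, and therefore equals $nH$ for some $n$.

The finite-dimensional space $H^0(Y,\mathcal O(nH))$ of meromorphic functions is spanned by eigenfunctions of $S^1$. The divisor of an eigenfunction is invariant, hence a multiple of $H$. So the eigenfunction or its inverse is holomorphic, and it is constant. Thus $|D|=\{nH\}$ and $D=H$.

A non-constant meromorphic function has distinct prime divisors of zeros and of poles, so there is none. This proves (1).

### The canonical bundle

Let $\Omega$ be a trivialising section of $K_V^{12}$. It determines a smooth positive volume form $|\Omega|^{1/6}$ on $V$. Near $E$, its pullback by $\Psi$ is comparable to $|dz_1\wedge dz_2\wedge d\ell|^2$, which descends to $N$ because $|\det A|=1$.

Since $e^{-2\pi i\operatorname{tr}R_0}=\zeta$, we have $\operatorname{tr}R\in\frac1{12}\mathbb Z$. By (3),
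$$|dz_1\wedge dz_2\wedge d\ell|=\text{const}\cdot|t|^{\operatorname{tr}R-1}\,|dZ_1\wedge dZ_2\wedge dt|.$$
So, in any continuous metric on $K_Y^{12}$, the norm of $\Omega$ is locally comparable to $|t|^{n_k}$, where
$$n_k=12(\operatorname{tr}R-1)=24k+12(\operatorname{tr}R_0-1).$$
This integer is positive for large $k$. Locally $|t|$ is comparable to the distance to $H$. Hence $\Omega$ extends to a holomorphic section of $K_Y^{12}$ with divisor $n_kH$.

By (1), $h^0(K_Y^{12j})=1$ for all $j\ge1$. So $Y$ has Kodaira dimension zero, and $n_k$ is a biholomorphic invariant. ∎

## 6. Surfaces in an arbitrary complex six-sphere

We turn to Theorem B; the notation of §§2–5 is no longer in force. Let $X$ be any complex six-sphere.

The exponential sequence identifies $\operatorname{Pic}X$ with the vector space $H^1(X,\mathcal O_X)$. A *general* $M\in\operatorname{Pic}X$ means one outside a proper analytic subset. For a vector bundle $B$, Riemann–Roch gives
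$$\chi(B\otimes M)=\chi(B),\qquad \sum_p(-1)^p\chi(\Omega_X^p)=2.\tag{6}$$
In particular, $\chi(D,B|_D)=0$ for every effective divisor $D$.

A non-zero holomorphic 3-form would be closed and not exact. So $K_X$ is non-trivial, and therefore not torsion. Thus $n\neq0$ in (1).

For each irreducible surface $\Sigma\subset X$, fix a resolution with a Gauduchon metric. This gives an additive degree $\deg_\Sigma:\operatorname{Pic}X\to\mathbb R$, with two standard properties [LT]:

- If $D$ is effective and does not contain $\Sigma$, then $\deg_\Sigma\mathcal O(D)\ge0$, with strict inequality when $D$ meets $\Sigma$.
- If $\deg_\Sigma L>0$, then $H^0(\Sigma,B\otimes L^{-j})=0$ for all large $j$.

**Lemma 6.1.** *Let $D$ be an effective divisor and $B$ a vector bundle on $X$.*

- (a) *If $L$ has positive degree on every component of $D$, then $H^0(D,B\otimes L^{-j})=0$ for all large $j$.*
- (b) *If $D$ is connected and has at least two components, then $H^*(D,B\otimes M)=0$ for general $M$.*

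*Proof.* The sheaf $\mathcal O_D$ has a filtration with quotients $\mathcal O_\Sigma(-D')$, where $\Sigma$ is a component and $0\le D'\le D$. This proves (a).

In (b), each component meets another, so some line bundle has positive degree on it. By semicontinuity, $H^0(\Sigma,B(-D')\otimes M)=0$ for general $M$. So $H^0(D,B\otimes M)=0$ for general $M$. Serre duality, with $\omega_D=K_X(D)|_D$, gives the same for $H^2$. Then $H^1=0$ because $\chi=0$. ∎

**Proposition 6.2.** *Every non-constant meromorphic function on $X$ is a holomorphic map $X\to\mathbb P^1$ and is constant on every irreducible surface. Consequently, a pencil on $X$ whose members are connected has no base points.*

*Proof.* Let $D_\lambda$, $\lambda\in\mathbb P^1$, be the level divisors of the function. Let $\mathcal S$ be the set of all their irreducible components. Suppose that one of the following holds:

1. the function has a point of indeterminacy $x$;
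2. it is a holomorphic map, but is non-constant on an irreducible surface $\Sigma_0$.

Put $Z=\{x\}$ and $L=\mathcal O(D_0)$ in the first case. Put $Z=\Sigma_0$ and $L=\mathcal O(\Sigma_0)$ in the second. Then $\deg_\Sigma L\ge0$ for all $\Sigma\in\mathcal S$, with strict inequality if $\Sigma$ meets $Z$.

Resolve the function and take the Stein factorisation $X'\to\Gamma\to\mathbb P^1$. The preimage of $Z$ maps onto $\mathbb P^1$, so it meets every fibre of $X'\to\Gamma$. Therefore $Z$ meets every connected component of every $D_\lambda$. It also meets all but finitely many $\Sigma\in\mathcal S$, because almost all fibres over $\Gamma$ are irreducible.

Suppose $\Sigma_1,\Sigma_2\in\mathcal S$ meet and $\deg_{\Sigma_1}L>0=\deg_{\Sigma_2}L$. Replace $L$ by $L^j(\Sigma_1)$ with $j$ large. All degrees on $\mathcal S$ remain non-negative, the positive ones remain positive, and the degree on $\Sigma_2$ becomes positive. After finitely many steps we have $L=\mathcal O(A)$, with $A$ effective and $\deg_\Sigma L>0$ for all $\Sigma\in\mathcal S$.

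For a vector bundle $B$, consider the analytic sets
$$Z_j=\{\lambda\in\mathbb P^1:H^0(D_\lambda,B\otimes L^{-j})\ne0\}.$$
By Lemma 6.1(a), each $\lambda$ lies in only finitely many $Z_j$. In particular, some $Z_j$ is finite. For all but finitely many $\lambda$, the divisors $D_\lambda$ and $A$ have no common component, and then $\lambda\notin Z_j$ implies $\lambda\notin Z_{j+1}$. It follows that $Z_j$ is empty for large $j$.

By semicontinuity and compactness of $\mathbb P^1$, a general $M$ therefore satisfies $H^0(D_\lambda,B\otimes M)=0$ for *all* $\lambda$. As in Lemma 6.1, Serre duality and $\chi=0$ give the same for $H^2$ and $H^1$.

Thus every non-zero section in the pencil induces an isomorphism
$$H^i(X,B\otimes M(-D_0))\to H^i(X,B\otimes M).$$
The determinant of this map is a homogeneous polynomial in two variables with no zero on $\mathbb P^1$. So both spaces are zero. Hence $\chi(B)=0$ for every $B$, contradicting (6).

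For the last assertion, the moving part of a pencil defines a holomorphic map, and the fixed part lies in finitely many fibres. If the general member is connected, the fixed part must be empty. ∎

## 7. Stability of the torus fibres

Let $f:X\to\mathbb P^1$ be a map from a complex six-sphere with connected fibres and general fibre a torus. Let $U$ be its set of regular values, and let $\Lambda$ be the local system of first homology groups over $U$.

The complex structure of the fibre over $t$ gives a splitting $\Lambda_{\mathbb C}=\Lambda_t^{1,0}\oplus\Lambda_t^{0,1}$. A flat local section $\delta$ of $\Lambda_{\mathbb C}$ determines a vertical holomorphic vector field $v_\delta$. The kernel of $\delta\mapsto v_\delta$ on each fibre is $\Lambda_t^{0,1}$, so $\Lambda^{0,1}$ is a holomorphic subbundle.

**Lemma 7.1.** *Suppose the fibre over $b$ is irreducible, with local monodromy $T$. For every $\delta\in\Lambda_{\mathbb R}^T$, the field $v_\delta$ extends holomorphically across this fibre.*

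*Proof.* Work over a small disc with coordinate $t$ centred at $b$. The canonical bundle is represented by a multiple of the reduced central fibre. Make a base change of order equal to the multiplicity, and normalise. The result is an étale cover with reduced central fibre and trivial canonical bundle. It suffices to extend $v_\delta$ on this cover. So assume that the central fibre is reduced, though possibly reducible, and that $\Omega$ is a nowhere vanishing 3-form.

Take a semistable reduction $h:Z\to\Delta_u$, with $t=u^e$, mapping to our family. Put
$$\mathcal H^i=R^ih_*\Omega^\bullet_{Z/\Delta}(\log Z_0).$$
These sheaves are locally free, and they are the canonical extensions of the cohomology bundles, with nilpotent residues ([St, §2], [PS, Chapter 11]). These facts require properness but no Kähler hypothesis. In particular, contraction with the invariant class $\delta$ extends to a map $\mathcal H^2\to\mathcal H^1$.

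The sections of $\mathcal F=h_*\Omega^1_{Z/\Delta}(\log Z_0)$ are closed on the fibres, so $\mathcal F\subset\mathcal H^1$. This subsheaf is saturated. Indeed, if $\theta\in\mathcal F$ has class in $u\mathcal H^1$, then $\theta|_{Z_0}$ is the differential of a global holomorphic function on $Z_0$. That function is constant, so $\theta\in u\mathcal F$.

Write the pullback of $\Omega$ as $\beta\wedge du$, where $\beta$ is a relative logarithmic 2-form. The contraction of $[\beta]$ with $\delta$ is a section of $\mathcal H^1$ that lies in $\mathcal F$ for $u\ne0$. By saturation, $\iota_{v_\delta}\beta$ extends to a relative logarithmic 1-form on $Z$.

At a general point of any component of the original central fibre, choose coordinates $(t,z_1,z_2)$. Then $(u,z_1,z_2)$ are coordinates on $Z$, and $\beta$ is a unit times $u^{e-1}dz_1\wedge dz_2$. So $u^{e-1}v_\delta$ is bounded, and $tv_\delta\to0$. Hence $v_\delta$ is holomorphic at such points, and everywhere by Hartogs' theorem. ∎

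**Proposition 7.2.** *No non-zero flat vector of $\Lambda_{\mathbb C}$ lies in $\Lambda_t^{0,1}$ for all $t$ in an open set.*

*Proof.* **An invariant functional.** The Leray sequence gives $H^0(\mathbb P^1,R^1f_*\mathbb Z)\cong H^2(\mathbb P^1,\mathbb Z)=\mathbb Z$. Let $\xi$ be a generator.

For a disc $\Delta\subset\mathbb P^1$ and a smooth fibre $F$ over it, van Kampen's theorem gives
$$\pi_1(f^{-1}\Delta)/\langle\!\langle\pi_1F\rangle\!\rangle\cong\mathbb Z/m_1*\cdots*\mathbb Z/m_r,\tag{7}$$
where the $m_i$ are the multiplicities of the singular fibres over $\Delta$. For a small disc this group is finite. So $\xi$ restricts to a non-zero monodromy-invariant functional on $\Lambda$.

**A special fibre.** The image of $\xi$ in $H^0(R^1f_*\mathcal O_X)=H^1(X,\mathcal O_X)$ has non-zero restriction to $H^1(F,\mathcal O_F)$. So a general $M$ restricts to a non-trivial element of $\operatorname{Pic}^0F$. Since $\Omega_X^p|_F$ is an iterated extension of trivial bundles, $H^*(F,\Omega_X^p\otimes M)=0$. By Lemma 6.1(b), the same vanishing holds on the reducible fibres.

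Thus the sheaves $R^if_*(\Omega_X^p\otimes M)$ are supported at finitely many points, all with irreducible fibres. By (6),
$$2=\sum_b\ \sum_{p,i}(-1)^{p+i}\operatorname{length}R^if_*(\Omega_X^p\otimes M)_b.$$
A nowhere vanishing holomorphic vector field near $f^{-1}(b)$ gives an exact Koszul complex with terms $\Omega^p_X\otimes M$. It therefore makes the inner sum zero. So there is an irreducible fibre on which every holomorphic vector field defined nearby has a zero. Let $T$ be its local monodromy.

By Lemma 7.1, the compact torus $\Lambda^T_{\mathbb R}/\Lambda^T$ acts faithfully by biholomorphisms near this fibre. A generator of a dense one-parameter subgroup has a zero, so the action has a fixed point. This has two consequences.

- (i) *$\xi$ vanishes on $\Lambda^T_{\mathbb R}$.* Indeed, the orbit loops are contractible in a neighbourhood of the fibre, and $\xi$ extends to this neighbourhood.
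- (ii) *If $\delta,\delta'\in\Lambda^T_{\mathbb R}$ and $v_\delta+iv_{\delta'}\equiv0$, then $\delta=\delta'=0$.* Indeed, the linearisations of both fields at the fixed point are skew-Hermitian, so both vanish. The linearised action is faithful.

**Conclusion.** Let $\mathcal K\subset\Lambda_{\mathbb C}$ consist of the flat vectors that have type $(0,1)$ on an open set. By analytic continuation, $\mathcal K$ is a local subsystem contained in $\Lambda^{0,1}$. Suppose $\mathcal K\neq0$, and put $\mathcal K_{\mathbb R}=(\mathcal K\oplus\bar{\mathcal K})\cap\Lambda_{\mathbb R}$.

By (ii), $T-1$ is invertible on $\mathcal K_{\mathbb R}$. So the invariant functional $\xi$ vanishes there. Hence $\Lambda'=\Lambda_{\mathbb R}/\mathcal K_{\mathbb R}$ has rank two, and it carries a holomorphically varying complex structure.

The local monodromies on $\Lambda'$ preserve orientation and are quasi-unipotent, so they have determinant one. They also preserve $\xi$, and they generate the monodromy group. Choose a basis $e_1,e_2$ with $\xi(e_1)=0$ and $\xi(e_2)=1$. Monodromy then changes the non-real period ratio $e_2/e_1$ only by real translations.

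The absolute value of the imaginary part of this ratio is therefore a positive harmonic function on $U$. Since $\mathbb P^1\setminus U$ is finite, it is constant. So the ratio is constant, and the monodromy on $\Lambda'$ is trivial.

It follows that $\Lambda_{\mathbb R}=\mathcal K_{\mathbb R}\oplus\Lambda^T_{\mathbb R}$. But $\xi$ vanishes on both summands, a contradiction. ∎

**Proposition 7.3.** *Let $\mathcal X\to\Delta_s$ be a smooth proper family with $X_0=X$, and let $F$ be a smooth fibre of $f$. Then a neighbourhood of $F$ in $\mathcal X$ admits a proper holomorphic submersion $(z,s)$ onto a bidisc, with central fibre $F$.*

*Proof.* Let $\Delta_t\subset U$ be a small disc centred at $f(F)$. A holomorphic section identifies $N=f^{-1}(\Delta_t)$ smoothly with $\mathbb T\times\Delta_t$, where $\mathbb T=\Lambda_{\mathbb R}/\Lambda$ acts by biholomorphisms. We first extend the function $t$ to all orders in $s$.

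**Reduction to an invariant deformation.** The $\mathbb T$-invariant Dolbeault forms compute $H^*(N,\mathcal O_N)$. The comparison map is injective by averaging. It is surjective because $R^qf_*\mathcal O_N$ is generated by the $(0,q)$-parts of constant forms. Since $T_N$ is an equivariant iterated extension of trivial bundles, the five lemma gives the same statement for $H^*(N,T_N)$.

Represent the induced formal deformation of $N$ by a Maurer–Cartan series $\sum_{j\ge1}\varphi_js^j$. Suppose $\varphi_1,\dots,\varphi_{j-1}$ are invariant. Then $\bar\partial\varphi_j$ is invariant. So $\varphi_j$ minus its average is closed and has average zero, and is therefore exact. A gauge transformation of order $s^j$ removes it. Thus we may assume that all $\varphi_j$ are invariant.

**The invariant case.** Put $\mathcal R=C^\infty(\Delta_t)[[s]]$. The invariant vector fields of deformed type $(0,1)$ form an $\mathcal R$-module closed under brackets. It has a basis
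$$A_0=\partial_{\bar t}+\mu\partial_t+a_0,\qquad A_i=\eta_i\partial_t+a_i\quad(i=1,2).$$
Here $\mu,\eta_i\in s\mathcal R$ and $a_i\in\mathcal R\otimes\Lambda_{\mathbb C}$. At $s=0$, the vectors $a_1,a_2$ form a frame of $\Lambda^{0,1}$.

Suppose $(\eta_1,\eta_2)\ne0$. After renumbering and passing to a smaller open set, $\eta_1$ is $s^j$ times a unit and divides $\eta_2$. Subtracting a multiple of $A_1$ from $A_2$, we arrange that $\eta_2=0$. The vertical elements of the module are then exactly the multiples of $a_2$. They include
$$[A_1,A_2]=\eta_1\partial_ta_2,\qquad[A_0,A_2]=(\partial_{\bar t}+\mu\partial_t)a_2.$$
Take the wedge product with $a_2$, cancel $\eta_1$, and set $s=0$. We find that the line spanned by $a_2|_{s=0}$ is constant. This contradicts Proposition 7.2.

So $\eta_1=\eta_2=0$. Using the $\bar\partial$-lemma on the disc, solve $A_0\hat t=0$ order by order, with $\hat t\in t+s\mathcal R$. Then $\hat t$ is killed by every $A_i$, so it is a formal holomorphic extension of $t$.

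**Convergence.** The normal bundle of $F$ in $\mathcal X$ is an extension of $\mathcal O_F$ by $\mathcal O_F$. So the Douady space of $\mathcal X$ has embedding dimension at most two at $[F]$. The equations $\hat t=z$ define a formal family over $\mathbb C[[z,s]]$, whose two tangent vectors frame this normal bundle. Hence the Douady space is smooth of dimension two at $[F]$, and its universal family maps isomorphically onto a neighbourhood of $F$.

The function $s$ is constant on each member of this family and has non-zero differential. It can therefore be taken as one of the two coordinates. ∎

## 8. Proof of Theorem B

Let $\pi:\mathcal X\to\Delta$ be a smooth proper family over a disc. Suppose that one member, which we may take to be $X_0$, is torus-fibred with integers $m,n$ as in (1). It suffices to prove the conclusion for every $X_s$.

**Step 1: the fibration extends to small $s$.** By Proposition 7.3, $X_s$ contains a family of disjoint tori $F_{z,s}$. A compact complex manifold with infinitely many irreducible hypersurfaces has a non-constant meromorphic function [Kr]. By Proposition 6.2, Stein factorisation and $b_1(X_s)=0$, we obtain a map $f_s:X_s\to\mathbb P^1$ with connected fibres that is constant on each $F_{z,s}$.

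Near $F_{0,s}$, the map $f_s$ is a non-constant function of $z$. Each $F_{z,s}$ is open and closed in its fibre, so it is the whole fibre, and this function of $z$ is injective. Thus $F_{0,s}$ is a smooth fibre of $f_s$.

The line bundle of the divisor $\bigcup_sF_{0,s}$ restricts to $f_s^*\mathcal O(1)$, with $h^0=2$. By Grauert's theorem, the $f_s$ fit together into a holomorphic map
$$\mathbf f:\pi^{-1}(\Delta')\to\mathbb P^1\times\Delta'$$
over a smaller disc $\Delta'$.

**Step 2: condition (1) holds for small $s$.** The sheaf $\mathbf f_*K_{\mathcal X}$ has rank one. So, after shrinking $\Delta'$, some $K_{\mathcal X}\otimes\mathbf f^*\mathcal O(j)$ has a non-zero section. Its divisor $\mathcal D$ misses the general fibre.

We show that $\mathcal D$ is the pullback of a $\mathbb Q$-divisor near each $b\in\mathbb P^1\times\{0\}$. Work with germs along $\mathbf f^{-1}(b)$. All fibres have dimension two, so each component of $\mathcal D$ dominates a curve germ $\Gamma$.

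Subtract rational multiples of the divisors $\mathbf f^*\Gamma$ and pass to a suitable multiple. We obtain an effective divisor $\mathcal D'$ that omits at least one component of each $\mathbf f^{-1}(\Gamma)$. By (1) for $X_0$, we may also assume that $\mathcal O(\mathcal D')$ is trivial on $\mathbf f^{-1}(b)$.

Suppose $\mathcal D'$ has a component over some $\Gamma$. The fibres are connected, so some omitted component $\mathcal W$ of $\mathbf f^{-1}(\Gamma)$ meets $\mathcal D'$ in a set dominating $\Gamma$. Resolution, Stein factorisation and semistable reduction give a proper family $Z\to\Delta_u$ that maps onto $\mathcal W$ and has reduced connected central fibre $Z_0$.

The section defining $\mathcal D'$ pulls back to a non-zero section on $Z$, with zeros on all nearby fibres. Divide it by the largest possible power of $u$. Its restriction to $Z_0$ is then a non-zero section of a trivial bundle, so it vanishes nowhere. The same then holds on nearby fibres, a contradiction.

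Hence $\mathcal D'=0$. So, near $X_0$, a power of $K_{\mathcal X}$ is the pullback of a line bundle on $\mathbb P^1\times\Delta'$. The degree of that bundle on $\mathbb P^1\times\{s\}$ is constant. Since $\operatorname{Pic}X_s$ is torsion-free, (1) holds with the same $m,n$ for all small $s$.

**Step 3: the whole disc.** The space $\mathcal X$ is homotopy equivalent to $S^6$, so $\operatorname{Pic}\mathcal X=H^1(\mathcal X,\mathcal O)$ is a vector space. As $n\ne0$, there is a line bundle $\mathcal L$ with $\mathcal L^n\cong K_{\mathcal X}^m$. For small $s$ it restricts to $f_s^*\mathcal O(1)$.

Thus $\pi_*\mathcal L$ is torsion-free of rank two on $\Delta$, hence free. A basis restricts to two linearly independent sections on every $X_s$. These define a pencil on every $X_s$, and the members of these pencils form a proper flat family over $\mathbb P^1\times\Delta$.

This family has a smooth torus as one fibre. So it is smooth over the complement of a proper analytic subset, and all its smooth fibres are deformations of a 2-torus. They are therefore tori [BHPV, Chapter VI]. A proper flat map is both open and closed, so all remaining fibres are connected as well.

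By Proposition 6.2, none of the pencils has a base point. They define a holomorphic map $\mathcal X\to\mathbb P^1\times\Delta$, which makes every $X_s$ torus-fibred with the same $m,n$.

**Step 4: multiplicities.** Fix $s_0$, and choose small disjoint closed discs around the critical values of $f_{s_0}$. For $s$ near $s_0$, all critical values of $f_s$ lie in their interiors. By Ehresmann's theorem for manifolds with boundary, the preimages of each disc under $f_s$ and $f_{s_0}$ are diffeomorphic, compatibly with the fibres over the boundary.

So the group (7) is unchanged. It is finite cyclic at $s_0$, while a free product of two or more non-trivial groups is infinite. Each multiple fibre therefore persists as a single fibre of the same multiplicity, and no new one appears. The multiplicities are locally constant, hence constant on $\Delta$. ∎
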